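\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\pa}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\fA}{\mathfrak A}
\newcommand{\sN}{\mathsf N}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\RStr}{\operatorname{Str}^{\mathrm{rel}}}
\newcommand{\LIM}{\operatorname{LIM}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\adeg}{\widehat{\deg}}

\title[Quillen metrics for Poincar\'e cusps]{Quillen metrics and arithmetic Riemann--Roch on K\"ahler manifolds with Poincar\'e cusps}
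\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using relative heat traces, a Quillen metric is constructed for complete K\"ahler metrics of Poincar\'e type on the complement of a simple normal crossing divisor, in any dimension. It is computed exactly in terms of the Quillen metric of a smooth metric. This gives an arithmetic Riemann--Roch theorem, in which the cusps contribute through the Gillet--Soul\'e $R$-genus of their normal bundles. It also gives a curvature formula for families whose cohomology may jump. For the complete K\"ahler--Einstein metrics on complements of smooth divisors, this is a higher-dimensional form of the theorem of Takhtajan and Zograf.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a compact K\"ahler manifold of dimension $n$ and let $D=D_1+\dots+D_q$ be a divisor with simple normal crossings. The complement $M=X\setminus D$ carries complete K\"ahler metrics of finite volume which, near a point where $D=\{z_1\cdots z_l=0\}$, are asymptotic to
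\begin{equation}\label{int.1}
\sum_{j\le l}a_j\frac{i\,dz_j\wedge d\bar z_j}{|z_j|^2y_j^2}+\omega',\qquad y_j=-\log|z_j|^2,
\end{equation}
with $\omega'$ a K\"ahler form in the remaining variables. These metrics of Poincar\'e type exist on every smooth quasi-projective variety \cite{CG}. Let $E\to X$ be a holomorphic vector bundle whose metric behaves like $\prod y_j^{\alpha_j}$. The Dolbeault Laplacian then has continuous spectrum, and the usual definition of the Quillen metric on $\lambda(E)=\det H^\bullet(X,E)$ does not apply.

When $D=\emptyset$, the Quillen metric is governed by the curvature theorem of Bismut, Gillet and Soul\'e \cite{BGS} and by the arithmetic Riemann--Roch theorem of Gillet and Soul\'e \cite{GS}. When $n=1$, both have been extended to cusps. Takhtajan and Zograf \cite{TZ} defined the determinant by the Selberg zeta function and found an additional curvature term, which Weng \cite{Weng} and Wolpert \cite{Wolpert} identified as a Chern form. Albin and Rochon \cite{AR} gave a heat kernel definition and explained this term as an eta form. They asked whether the theory of \cite{BGS} can be carried over to non-compact fibres, so that the kernel is allowed to jump. For curves this was done by Finski \cite{Fi1,Fi2}. The arithmetic theorem for curves is due to Freixas i Montplet \cite{Fr}; see also \cite{FP}.

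In higher dimensions there is an arithmetic intersection theory for singular metrics \cite{BKK} and an asymptotic Hilbert--Samuel formula \cite{BF}. There is also a families index theorem for fibred cusps without corners \cite{AR2}, and a curvature formula for asymptotically cylindrical Calabi--Yau manifolds \cite{CMR}. We know of no earlier Quillen metric for \eqref{int.1} when $n\ge2$.

The present paper treats all dimensions and arbitrary crossings, for the admissible metrics of \S\ref{s1}. Each $D_i$ has a type $(a_i,b_i,\alpha_i)$, where $b_i$ measures a term $y_i^{-1}\log y_i$ in the K\"ahler potential and $\alpha_i<1$. Let $D_I=\bigcap_{i\in I}D_i$, with $D_\emptyset=X$. Let $T_I$ be its logarithmic tangent bundle and $N_i$ the normal bundle of $D_i$. All these bundles inherit metrics from $M$. Put
\begin{gather*}
\varphi(x)=\frac1{1-e^{-x}}-\frac1x,\qquad \eta(x)=\varphi(x)-\frac12,\\
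R(x)=\sum_{j\text{ odd}}\Big(2\zeta'(-j)+\big(1+\tfrac12+\dots+\tfrac1j\big)\zeta(-j)\Big)\frac{x^j}{j!}.
\end{gather*}
The \textbf{main result}, theorem~\ref{main}, computes the spectrally defined Quillen metric exactly. On an arithmetic variety it reads
\begin{multline}\label{ARR}
\adeg\big(\lambda(E),\|\cdot\|_Q\big)=\sum_I\adeg\Big(\widehat{\Td}(T_I)\,\widehat{\ch}(E)\prod_{i\in I}\varphi(\hat c_1(N_i))\,\Big|\,D_I\Big)\\
-\frac12\int_X\Td(X)\ch(E)R(T_\emptyset)-\frac12\sum_i\int_{D_i}\Td(D_i)\ch(E)\,S_i(c_1(N_i)).
\end{multline}
Here $R(T_\emptyset)$ is the additive genus, and $S_i$ is the series
\begin{equation}\label{genus}
S(x)=\Big(\frac{1-\alpha}2+\frac b2\frac d{dx}\Big)\big(R(x)-\eta(x)\log a\big)+\frac{\log a}2\,\varphi(x)+\frac{\log2}2
\end{equation}
for $(a,b,\alpha)=(a_i,b_i,\alpha_i)$. In a family over a base $B$, we obtain (theorem~\ref{curv})
\begin{equation}\label{int.4}
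c_1\big(\lambda(E),\|\cdot\|_Q\big)=\sum_I\Big[\int_{D_I/B}\Td(T_I)\ch(E)\prod_{i\in I}\varphi(c_1(N_i))\Big]_{[2]}
\end{equation}
at the level of forms, with no assumption on the rank of the cohomology. This answers the question of \cite{AR} for these metrics in every dimension. For hyperbolic curves, \eqref{ARR} and \eqref{int.4} reduce to the theorems of \cite{Fr} and \cite{TZ}.

Admissible metrics include the Carlson--Griffiths metrics for any $D$. When $D$ is smooth and $K_X+D$ is ample, they include the complete K\"ahler--Einstein metric, by a theorem of Rochon and Zhang \cite{RZ}. We do not treat the K\"ahler--Einstein metric when $D$ has crossings, nor cusps of other shapes, such as complex hyperbolic ones.

Our traces are relative ones, as in M\"uller \cite{Mu}. We subtract acyclic complexes attached to all the strata, which removes the trace defect at infinity. The difference $\delta$ between the Quillen metric and its algebraic counterpart is then shown to be independent of the metrics, to depend only on the normal bundles, and to be a characteristic number. The second step is related to Finski's compact perturbation theorem \cite{Fi1}. Finally, $S$ is determined by a functional equation coming from a double cover.

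The paper is organized as follows. In \S\ref{s1}--\S\ref{s3} we define the metrics, the relative supertrace and the Quillen metric. In \S\ref{s4} we construct the algebraic counterpart. In \S\ref{s5} we prove a local index formula and deduce the invariance of $\delta$. In \S\ref{s6} and \S\ref{s7} we show that $\delta$ is a characteristic number, and in \S\ref{s8} we compute it. The curvature formula and the K\"ahler--Einstein case are in \S\ref{s9}.

\numberwithin{equation}{section}

\section{Cusp metrics along a normal crossing divisor}\label{s1}

We use the conventions of \cite{GS}:
\[
\omega=i\sum\langle\pa_{z_j},\pa_{z_k}\rangle\,dz_j\wedge d\bar z_k,\qquad dv=\frac{\omega^n}{(2\pi)^nn!},\qquad \Box=(\db+\db^*)^2 .
\]
The $D_i$ are smooth but need not be connected. Put $M_I=D_I\setminus\bigcup_{j\notin I}D_j$, and let $s_i$ be the canonical section of $L_i=\cO(D_i)$. In estimates, $\eps$ and $C$ denote positive constants that may change from line to line.

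An \textbf{adapted chart} is a small polydisc in which, after relabelling, $D_j=\{z_j=0\}$ for $j\le l$ and the other components are absent. There we put
\[
y_j=-\log|z_j|^2,\qquad \rho_j=1/y_j,\qquad r_j=\log y_j,\qquad \theta_j=\arg z_j .
\]
Following \cite{RZ}, let $\cC$ be the ring of smooth functions on $M$ which are polyhomogeneous in $(\rho_1,\dots,\rho_l)$, and whose expansion at $\rho_j=0$ has coefficients independent of $\theta_j$. Only the terms $1$ and $\rho_j^\mu\log^p\rho_j$ with $\mu>0$ are allowed. A change of adapted chart changes $y_j$ by a smooth function on $X$, so $\cC$ is well defined. In global formulas we take $y_i=1-\log|s_i|^2$, for a smooth metric on $L_i$ with $|s_i|\le1$. All versions of $r_i$ agree up to $O(\rho_i)$.

The \textbf{cusp frame} consists of the vectors $y_jz_j\pa_{z_j}$ for $j\le l$ and $\pa_{z_j}$ for $j>l$. Fix $a_i>0$, $b_i\in\bbR$ and $\alpha_i<1$. A pair $(g,h)$ of Hermitian metrics on $TM$ and $E|_M$ is \textbf{admissible} if the following hold.
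\begin{itemize}
\item[(i)] The matrix of $g$ in the cusp frame has entries in $\cC$ and is uniformly positive. At $\rho_i=0$, the vector $y_iz_i\pa_{z_i}$ has squared norm $a_i$ and is orthogonal to the others.
\item[(ii)] In local frames of $E$ on $X$, the matrix of $h\prod y_i^{-\alpha_i}$ has entries in $\cC$ and is uniformly positive.
\end{itemize}
Restricting $g$ and $h\prod_{i\in I}y_i^{-\alpha_i}$ gives an admissible pair on each $M_I$. We call $(g,h)$ \textbf{admissible K\"ahler} in the class of a K\"ahler form $\omega_0$ on $X$ if moreover
\begin{equation}\label{pot}
\omega=\omega_0+i\pa\db\Big(u-\sum_ia_i(1+b_i\rho_i)\log y_i\Big),
\end{equation}
where $u\in\cC$ has an expansion $u_0+u_1\rho_i+O(\rho_i^{1+\eps})$ at each $D_i$. Examples of every type are obtained in every class by taking $u=0$ and the $|s_i|$ small.

By \eqref{pot}, the disc $\{|z_i|\le s\}$, with the other coordinates fixed, has area
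\begin{equation}\label{area}
\frac{2\pi a_i}{\hat y+b_i\log\hat y+o(1)},\qquad \hat y=-\log\|s\,\pa_{z_i}\|^2,
\end{equation}
for a unique metric $\|\cdot\|$ on $N_i$, whose coefficients lie in the ring $\cC$ of $D_i$. This is the \textbf{normal metric}. For hyperbolic curves it is the dual of Wolpert's metric \cite{Wolpert}. We write $\Theta_i=2\pi c_1(N_i)$ for its curvature form.

Around a point $z^0\in M$ we use the \textbf{quasi-chart}
\[
z_j=z_j^0\exp(y_j(z^0)\xi_j)\quad(j\le l),\qquad z_j=z_j^0+\xi_j\quad(j>l),
\]
with $\xi$ in a ball of fixed radius. After a constant rescaling of the frame of $E$, the metrics become uniformly positive smooth functions of $\xi$, with values in $\cC$ as functions of $z^0$. The points of the ball are identified by the translations
\begin{equation}\label{deck}
\xi\mapsto\xi+2\pi i\,m\rho,\qquad m\rho=(m_j\rho_j(z^0))_{j\le l},\quad m\in\bbZ^l .
\end{equation}
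The quasi-chart therefore has multiplicity $O(\nu)$, where $\nu=\prod y_j$. A set on which each $r_i$ varies in a unit interval has uniformly bounded measure for $\nu\,dv$.

\section{The $\db$-operator and its models at infinity}\label{s2}

The first lemma is a uniform version of the $L^2$ Dolbeault lemma; compare Fujiki \cite{Fu}.

\begin{lemma}\label{dolb}
Suppose that in a fixed finite atlas of adapted charts, $(g,h)$ is $C$-quasi-isometric to a product of discs. Suppose each disc has a metric $\varrho(y)|dz/z|^2$ and a weight $w(y)$, $y\ge1$, such that $w(1)=1$, $\int e^yw\varrho\,dy=\infty$ and
\[
C^{-1}e^{-y}\le\varrho\le C,\qquad w(y)\le Ce^{\frac34|y-y'|}w(y'),\qquad \int_y^\infty w\varrho\cdot\int_1^yw^{-1}\le C .
\]
Then $\ker\Box=H^\bullet(X,E)$, and the rest of the spectrum has a positive lower bound. This bound, and the norm of the map sending a closed $L^2$ form to its class, are controlled by $C$.
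\end{lemma}

\begin{proof}
On a disc, $f(y)z^k$ and its $\db$ have squared norms $\int|f|^2e^{-ky}w\varrho\,dy$ and $\int|f'|^2e^{-ky}w\,dy$. Recover $f$ from $f'$ by integrating from the outer circle if $k\ge0$, and from $y=\infty$ if $k<0$. This is uniformly bounded, by Schur's test for $k\ne0$ and by the weighted Hardy inequality \cite{Muck} for $k=0$. So $\db$ has a bounded right inverse $G$, which we take with range orthogonal to the kernel. The kernel consists of functions holomorphic at the origin; let $\Pi$ be the projection onto it.

On a polydisc, $\sum_j\Pi_1\cdots\Pi_{j-1}G_j$ is then a bounded homotopy, so the $L^2$ complex is a fine resolution of $\cO(E)$. The \v Cech--Dolbeault zigzag uses only these homotopies, finitely many refinements of the cover, and fixed partitions of unity. It sends a closed $L^2$ form to a holomorphic cocycle of controlled supremum norm. If the class vanishes, the open mapping theorem gives a controlled holomorphic primitive of the cocycle. The reverse zigzag then gives a controlled $L^2$ primitive of the form, which is the asserted spectral bound.
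\end{proof}

The lemma applies to admissible pairs, with $\varrho=y^{-2}$ and $w=y^{\alpha_i}$.

Put $c_i=(1-\alpha_i)/2>0$. Let $K_i$ be the complex, in degrees $0$ and $1$,
\[
a_i^{-1/2}(\pa_{r_i}+c_i):H^1_0(0,\infty)\longrightarrow L^2(0,\infty).
\]
It is acyclic, and its Laplacian is at least $c_i^2/a_i$. Consider the Hilbert complexes
\[
\mathcal H_I=L^2\Omega^{0,\bullet}(M_I,E)\,\hat\otimes\,\bigotimes_{i\in I}K_i,\qquad I\subset\{1,\dots,q\}.
\]
On each of them we write $\db$, $\Box$ and $\sN$ for the differential, the Laplacian and the total degree. The functions $r=(r_1,\dots,r_q)$ are defined on all of them. We modify $r_i$ to be constant near $r_i=0$. Let $(\chi_p(r))_{p\in\bbZ^q}$ be a partition of unity by translates of one compactly supported function.

Let $H^m$ be the Sobolev scale of $(1+\Box)^{1/2}$. We say that an operator has \textbf{order} $\mu$ if it is bounded from $e^{\beta\cdot r}H^{m+\mu}$ to $e^{\beta\cdot r}H^m$ for all $m\in\bbZ$ and $\beta\in\bbR^q$. It is \textbf{$i$-small} of that order if this remains true after multiplication by $e^{\eps r_i}$, for a fixed small $\eps$. On $M$, elliptic estimates in quasi-charts give $|f(z)|^2\le C\nu(z)\|f\|_{H^m}^2$ for $m>n$, and similarly on the other spaces. Hence $\chi_p:H^m\to L^2$ is Hilbert--Schmidt, and of trace class for larger $m$, uniformly in $p$.

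For $i\notin I$ define $U:\mathcal H_{I\cup\{i\}}\to\mathcal H_I$ as follows. In an adapted chart, for $r_i$ large, send the components $f_0,f_1$ of degrees $0,1$ in $K_i$ to
\[
y_i^{c_i}\big(a_i^{-1/2}f_0+\db r_i\wedge f_1\big),
\]
extended independently of $\theta_i$. Then patch with a partition of unity. The operators $U$ and $U^*$ have order $0$, and
\begin{equation}\label{small}
1-U^*U,\quad 1-UU^*,\quad \db U-U\db,\quad \db^*U-U\db^*,\quad \chi_pU-U\chi_p
\end{equation}
are $i$-small of finite order, uniformly in $p$. Indeed, take first a single chart with the product metrics of the standard cusp and $M_{\{i\}}$. For large $r_i$ the operators \eqref{small} then vanish, except for $1-UU^*$. This is the projection onto the nonzero Fourier modes in $\theta_i$, where $y_i\pa_{\theta_i}$ has an inverse of size $\rho_i$. Changing the chart, or passing to the true metrics, produces errors $O(\rho_i^\eps)$ with all cusp derivatives.

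Let $\fA$ be the algebra of families $A=(A_I)$ of some finite order $\mu$ such that every $A_IU-UA_{I\cup\{i\}}$ is $i$-small of order $\mu$. Let $\fA^{-\infty}$ be the ideal where every $\mu$ is allowed. For $A\in\fA^{-\infty}$ put
\[
\Str_pA=\sum_I(-1)^{|I|}\Str(\chi_pA_I),\qquad \RStr A=\sum_p\Str_pA .
\]

\begin{proposition}\label{trace}
The sum defining $\RStr$ converges absolutely, and $\RStr$ vanishes on supercommutators $[\fA,\fA^{-\infty}]$. The heat operator lies in $\fA^{-\infty}$. If $A\in\fA$ is a bounded bundle endomorphism and $\Pi$ is the harmonic projection on $M$, then
\begin{gather}
|\Str_p(Ae^{-t\Box})|\le Ct^{-C}e^{Ct-\eps|p|},\label{box}\\
\RStr(Ae^{-t\Box})=\Str(A_\emptyset\Pi)+O(e^{-\eps t})\qquad(t\ge1).\label{large}
\end{gather}
\end{proposition}

\begin{proof}
Choose $i$ with $p_i$ maximal, and pair $I$ with $I\cup\{i\}$. By \eqref{small}, modulo $O(e^{-\eps p_i})$,
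\[
\Str(\chi_pA_I)\equiv\Str(\chi_pA_IUU^*)\equiv\Str(\chi_pUA_{I\cup\{i\}}U^*)\equiv\Str(\chi_pA_{I\cup\{i\}}).
\]
So $\Str_pA=O(e^{-\eps|p|})$, with a constant controlled by finitely many seminorms of $A$. The terms $\Str_p(A\chi_{p'}B)$ are thus $O(e^{-\eps|p|})$. They are also $O(e^{-|p-p'|})$, by the weighted bounds. Their double series converges absolutely, and exchanging the sums gives the trace property.

The energy estimate for $e^{-\beta\cdot r}\Box e^{\beta\cdot r}$ shows that $e^{-t\Box}$ has order $0$ with norms $O(e^{Ct})$, and every order with norms $O(t^{-C}e^{Ct})$. In the formula
\[
e^{-t\Box}U-Ue^{-t\Box}=-\int_0^te^{-(t-s)\Box}(\Box U-U\Box)e^{-s\Box}\,ds
\]
one of the two times is at least $t/2$. This proves that $e^{-t\Box}\in\fA^{-\infty}$, and gives \eqref{box}.

The spectral gaps give $|\Str_p(Ae^{-t\Box})-\Str(\chi_pA_\emptyset\Pi)|\le Ce^{-\eps t}$ for $t\ge1$, uniformly in $p$. Taking $t$ to be a small multiple of $|p|$ and using \eqref{box}, we see that $\Str(\chi_pA_\emptyset\Pi)$ decays exponentially in $p$. Now use the gap estimate for $|p|\le C't$ and \eqref{box} for $|p|>C't$, with $C'$ large. This gives \eqref{large}.
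\end{proof}

Equivalently, $\RStr(Ae^{-t\Box})$ is the limit as $r_*\to\infty$ of the alternating sum of the integrals of the diagonal kernels over $\{\max r_i\le r_*\}$. It does not depend on the metrics on the $L_i$. The trace property and \eqref{large} give the McKean--Singer formula
\begin{equation}\label{MS}
\RStr e^{-t\Box}=\chi(X,E)\qquad(t>0).
\end{equation}

\section{The spectral zeta determinant}\label{s3}

\begin{proposition}\label{expansion}
Let $A\in\fA$ be a bundle endomorphism with coefficients in $\cC$. As $t\to0$, $\RStr(Ae^{-t\Box})$ has a complete asymptotic expansion in terms $t^\mu\log^pt$. The expansion depends only on the data near the support of $A$. It is uniform for data that are bounded in $\cC$ with fixed exponents.
\end{proposition}

\begin{proof}
By finite propagation speed, the diagonal heat kernel on $M$ is, up to $O(t^\infty\nu)$, the sum over \eqref{deck} of the heat kernel of the quasi-chart. The usual parametrix in that chart gives
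\begin{equation}\label{levi}
\operatorname{str}(Ae^{-t\Box})(z,z)=\sum_{j<J}t^{j/2-n}\sum_{m\in\bbZ^l}F_j\Big(z,\frac{m\rho}{\sqrt t}\Big)+O(t^{J/2-n}\nu).
\end{equation}
Here $F_j(z,v)$ is a polynomial times a Gaussian in $v$. Its coefficients lie in $\cC$ and are universal functions of the jets of the data at $z$. The same holds on $M_I$, and the half-line factors have their classical expansions.

For $r_*\in[1/t,2/t]$, the truncation at $r_*$ changes $\RStr$ by $O(t^\infty)$, by \eqref{box}. The remainder in \eqref{levi} contributes $O(t^{J/2-n-q})$. The truncated integrals of the other terms are polynomials in $r_*$ up to $O(t^\infty)$. We may therefore replace them by their constant terms, that is, by Hadamard finite parts.

It suffices to expand these finite parts in one pair of variables $(\rho_j,v_j)$ at a time, treating the others as parameters. The volume element is $d\rho_j$ times a function in $\cC$. The finite part is the constant Laurent coefficient at $w=0$ after inserting $\rho_j^w$. The term $m_j=0$ is independent of $\tau=\sqrt t$. For the others,
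\[
\int_0^\infty\rho^w\sum_{m\ne0}F\Big(\rho,\frac{m\rho}\tau\Big)d\rho=\sum_{m\ge1}\Big(\frac\tau m\Big)^{1+w}\int_\bbR|v|^wF\Big(\frac{\tau|v|}m,v\Big)dv .
\]
A term $\rho^\mu\log^p\rho\,f(v)$ of $F$ contributes $\pa_\mu^p\big[\tau^{1+\mu+w}\zeta(1+\mu+w)\int|v|^{\mu+w}f\big]$. A remainder $O(\rho^J)$ contributes $O(\tau^{1+J})$.
\end{proof}

Put $\vartheta(t)=-\RStr(\sN e^{-t\Box})$. By propositions~\ref{trace} and~\ref{expansion},
\[
\zeta_E(s)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}\big(\vartheta(t)-\vartheta(\infty)\big)\,dt
\]
is meromorphic on $\bbC$. Let $\zeta_E'(0)$ be the coefficient of $s$ in its Laurent series at $0$. The \textbf{Quillen metric} on $\lambda(E)=\bigotimes_p(\det H^p(X,E))^{(-1)^p}$ is
\[
\|\cdot\|_Q^2=e^{\zeta_E'(0)}\|\cdot\|_{L^2}^2 .
\]
For $D=\emptyset$ this is the metric of \cite{GS}. The relative supertrace is multiplicative on products. So by \eqref{MS}, the K\"unneth isomorphism
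\begin{equation}\label{kunneth}
\lambda(E\boxtimes E')=\lambda(E)^{\chi(E')}\otimes\lambda(E')^{\chi(E)}
\end{equation}
is an isometry for product metrics.

Write $\LIM f$ for the constant Laurent coefficient of $\Gamma(s)^{-1}\int_0^1t^{s-1}f(t)\,dt$ at $s=0$. It equals $\lim_{t\to0}f(t)$ when this limit exists.

\begin{proposition}\label{anomaly}
Consider a smooth path of admissible pairs with fixed $a_i,\alpha_i$, not necessarily K\"ahler. Let $Q\in\fA$ be the logarithmic derivative of the $L^2$ products. Then the derivative of $\log\|\cdot\|_Q^2$ is $\LIM\RStr(Qe^{-t\Box})$. In particular, it depends only on the data near the support of the variation.
\end{proposition}

\begin{proof}
We have $\dot\Box=[\db,[\db^*,Q]]$ and $[\sN,\db]=\db$. Duhamel's formula and the trace property give
\[
\dot\vartheta=t\RStr(\sN\dot\Box e^{-t\Box})=t\RStr(Q\Box e^{-t\Box})=-t\,\pa_t\RStr(Qe^{-t\Box}).
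\]
So the derivative of $\zeta_E'(0)$ is $\LIM\RStr(Qe^{-t\Box})-\Str(Q_\emptyset\Pi)$. The derivative of $\log\|\cdot\|^2_{L^2}$ is $\Str(Q_\emptyset\Pi)$.
\end{proof}

\section{The intersection metric}\label{s4}

Let $\Phi$ be a characteristic form and $h_\sigma$ a path of metrics with curvature $F_\sigma$. The Bott--Chern form
\[
\widetilde\Phi=\int_0^1\pa_s|_{s=0}\,\Phi\Big(\frac i{2\pi}F_\sigma+s\,h_\sigma^{-1}\dot h_\sigma\Big)d\sigma
\]
satisfies $-\frac i{2\pi}\pa\db\widetilde\Phi=\Phi(h_1)-\Phi(h_0)$. We use three theorems about smooth K\"ahler metrics on compact manifolds.
\begin{itemize}
\item A change of metrics changes $\log\|\cdot\|_Q^2$ by $\int_X\widetilde{\Td\ch}$ \cite{BGS}.
\item For a proper, locally K\"ahler submersion, the Quillen metric is smooth on the determinant bundle. Its Chern form is the degree two part of the fibre integral of $\Td\ch$ \cite{BGS}.
\item On a regular projective flat scheme over $\bbZ$, the degree $\adeg(\lambda(E),\|\cdot\|_Q)$ equals $\adeg(\widehat\Td(TX)\widehat\ch(E))-\frac12\int_X\Td(X)\ch(E)R(TX)$ \cite[Theorem~7]{GS}.
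\end{itemize}

Let $(g,h)$ be admissible K\"ahler. On $M_I$ consider the bounded form
\[
\Phi_I=\Td(T_I)\ch(E)\prod_{i\in I}\varphi(c_1(N_i)),
\]
computed with the induced metrics. Choose auxiliary smooth Hermitian metrics $g^0$ on $X$, $h^0$ on $E$, and metrics on the $L_i$. We construct a current $\gamma$ with
\begin{equation}\label{gamma}
-\tfrac i{2\pi}\pa\db\gamma=\sum_I\Phi_I\,\delta_{D_I}-\Td(g^0)\ch(h^0)
\end{equation}
as the sum of the potentials of four replacements. In the first three, $T_I$ has the smooth metric $g^0+\sum_{j\notin I}|\pa y_j|^2$.

(a) Let $\mathrm{At}$ be the Atiyah bundle of $(L_1,\dots,L_q)$, metrized by its Chern splitting. There are exact sequences
\[
0\to\cO^q\to\mathrm{At}\to TX\to0,\qquad 0\to T_\emptyset\to\mathrm{At}\to\bigoplus L_i\to0,
\]
where the last map differentiates the $s_i$. Their Bott--Chern forms replace $\Td(TX)$ by $\Td(T_\emptyset)\prod\Td(L_i)$.

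(b) Write $\Td(L_i)=1+c_1(L_i)\varphi(c_1(L_i))$. For each $i$ in turn, replace the factor $c_1(L_i)$ by $\delta_{D_i}$, with potential $-\log|s_i|^2$.

(c) On $D_I$, replace $T_\emptyset$ by $T_I$, using $0\to\cO^I\to T_\emptyset|_{D_I}\to T_I\to0$.

(d) On $M_I$, pass to the singular metrics. Follow the path
\[
g^0+\sum_{j\notin I}y_j^{-2\sigma}|\pa y_j|^2,\qquad h^0\prod_{j\notin I}y_j^{\sigma\alpha_j},\qquad 0\le\sigma\le1,
\]
and then the linear path to the given metrics on $T_I$, $E$ and $N_i$.

To justify (d), use the frame $y_j(z^0)^\sigma z_j\pa_{z_j}$, $\pa_{z_{j'}}$ in a quasi-chart. The Gram matrices and their inverses are bounded with all $\xi$-derivatives, and each $\sigma$-derivative costs a factor $O(1+|r|)$. The volume of $\{|r|>r_*\}$ decays exponentially. So the Bott--Chern forms are integrable and Stokes' formula holds. Paths with these bounds form a convex set, so the integrals do not depend on the path. Integrating \eqref{gamma} gives
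\begin{equation}\label{HRR}
\sum_I\int_{M_I}\Phi_I=\chi(X,E).
\end{equation}

Let $\|\cdot\|_{Q,0}$ be the Quillen metric of $(g^0,h^0)$. If $g^0$ is not K\"ahler, we define it by imposing the first of the three theorems above. The \textbf{intersection metric} is given by
\[
\log\|\cdot\|_{\mathrm{int}}^2=\log\|\cdot\|_{Q,0}^2+\int_X\gamma-\sum_i\int_X\Td(X)\ch(E)R(c_1(L_i)).
\]
The construction of $\gamma$ works with parameters. Interpolate between two auxiliary choices over $X\times\bbP^1$. By \eqref{gamma}, the logarithm of the intersection metric is harmonic on $\bbP^1$, hence constant. So this metric is independent of the auxiliary choices. By (d), a change of $(g,h)$ changes $\log\|\cdot\|^2_{\mathrm{int}}$ by
\begin{equation}\label{varint}
\sum_I\int_{M_I}\widetilde\Phi_I .
\end{equation}

In the \textbf{arithmetic situation}, $X$ and the nonempty $D_I$ come from regular projective flat schemes over $\bbZ$, with $D_I$ of codimension $|I|$. The bundle $E$ is defined on the model, and the metrics are invariant under conjugation. The sequences in (a) and (c) define $T_I$ as a virtual bundle and give its arithmetic Todd class, as in \cite{GS}. For smooth models it is the usual bundle. Arithmetic degrees for the singular metrics are defined, in the manner of \cite{BKK}, by subtracting half the Bott--Chern integrals in (d). Each of the replacements (a)--(d) lowers the arithmetic degree by half the integral of its potential. The theorem of Gillet and Soul\'e therefore gives
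\begin{equation}\label{intARR}
\adeg(\lambda(E),\|\cdot\|_{\mathrm{int}})=\sum_I\adeg(\widehat\Phi_I\,|\,D_I)-\frac12\int_X\Td(X)\ch(E)R(T_\emptyset).
\end{equation}

Our goal is to compute the \textbf{defect}
\[
\delta(X,D,E)=\log\big(\|\cdot\|_Q^2\big/\|\cdot\|_{\mathrm{int}}^2\big).
\]
It vanishes when $D=\emptyset$.

\section{A local formula for the index}\label{s5}

\begin{theorem}\label{local}
If $(g,h)$ is admissible K\"ahler and $f\in C^\infty(X)$, then
\[
\lim_{t\to0}\RStr(fe^{-t\Box})=\sum_I\int_{M_I}f\,\Phi_I .
\]
\end{theorem}

\begin{proof}
By \eqref{box} we may truncate at $r_*=C\log(1/t)$. We first treat $M$, in an adapted chart. Consider the contribution of a translation \eqref{deck} for which $m$ has support $I$. Put $\tau=\sqrt t$ and $v=2\pi m\rho/\tau$, so that $\rho_i\le\tau|v|$ for $i\in I$. The error terms below may contain powers of $1+|v|$, which are absorbed by a Gaussian factor.

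The operator $2\Box$ is the square of a Dirac operator. Let $\sigma_\tau$ be the Clifford symbol map, multiplied by $\tau^{-p}$ in degree $p$. Up to $O(\tau^2)$ it turns Clifford products into exterior products. By Getzler's rescaling \cite[Chapter~4]{BGV}, in the synchronous frame at $z$ on the quasi-chart,
\[
t^n\sigma_\tau\big(e^{-t\Box}(\exp_z\tau w,z)\big)=\mathcal M_z(w)+O(\tau e^{-|w|^2/C})+O(t^\infty).
\]
Here $\mathcal M_z$ is Mehler's kernel for the curvature at $z$, and $\mathcal M_z(0)$ gives the form $\Td\ch$. Our contribution is the supertrace of this kernel composed with the holonomy along the geodesic loop at $z$ in the class $m$.

We compute the holonomy. Averaging the potential over the $\theta_i$, $i\in I$, changes the metric by $O(\tau^\infty)$. So we may assume that $Z=2\pi\sum m_i\pa_{\theta_i}$ is a Killing field. In the quasi-chart $Z$ is a constant field of size $O(\tau)$, so its orbit and the geodesic bound a surface of area $O(\tau^3)$. The holonomy of the tangent bundle is thus $\exp(\pm\nabla Z+O(\tau^3))$, the sign depending on the orientation. That of the twisting bundle is $1+O(\tau)$.

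As a two-form, $\nabla\pa_{\theta_i}$ is a constant multiple of $i\pa\db\mu_i$, where $\mu_i$ is the moment map. By \eqref{pot} and \eqref{area}, $\mu_i=a_i/Y_i+O(\rho_i^{2+\eps})$ with $Y_i=\hat y_i+b_i\log\hat y_i$. Hence
\[
i\pa\db\mu_i=2a_iY_i^{-3}\,i\pa Y_i\wedge\db Y_i-a_i\rho_i^2\big(\Theta_i-b_i\,i\pa r_i\wedge\db r_i\big)+O(\rho_i^{2+\eps}).
\]
The first term is decomposable. Accordingly $\pm\nabla Z=\sum_{i\in I}A_i+A'+O(\tau^{2+\eps})$, where $A'=O(\tau^2)$ and $A_i=O(\tau)$ is a rotation of a single plane. These planes are orthogonal up to $O(\tau^\eps)$. All commutators are therefore $O(\tau^{2+\eps})$, and the holonomy is $\prod e^{A_i}\cdot\exp(A'+O(\tau^{2+\eps}))$. The spin lift of $e^{A_i}$ has Clifford degree two. So the rescaled symbol of the holonomy is
\[
\tau^{-|I|}\Big(\prod_{i\in I}\kappa_i\,v_i\,d\rho_i\wedge d\theta_i\,\exp(\kappa_i'v_i\rho_i\Theta_i/\tau)+O(\tau^\eps)\Big),
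\]
where $\kappa_i,\kappa_i'$ depend only on $a_i$. The term containing $b_i$ has been annihilated by $d\rho_i\wedge d\theta_i$.

Up to $O(\tau^\eps)$, the curvature is that of the product of $M_I$ with hyperbolic planes. The curvature forms along these planes are also annihilated by the factors $d\rho_i\wedge d\theta_i$. Mehler's kernel may thus be replaced by $\Td(T_I)\ch(E)\prod e^{-\kappa_i''v_i^2}$. The sum over $m$ of all the errors is $O(\tau^\eps\nu)$, and its integral is $O(\tau^\eps r_*^q)=o(1)$. In the main term, summation over $m_i$ and integration over $\rho_i$ give a constant multiple of
\[
\sum_{m\ge1}\frac1m\int_\bbR v\,e^{-\kappa_i''v^2}\exp\Big(\frac{\kappa_i'v|v|\Theta_i}{2\pi m}\Big)dv,
\]
with a cutoff that is even in $v$ and tends to $1$. The even powers of $\Theta_i$ drop out, and the odd powers give convergent series. So the limit on $M$ is
\[
\sum_I\int_{M_I}f\Td(T_I)\ch(E)\prod_{i\in I}\eta_{a_i}(c_1(N_i))
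\]
for universal power series $\eta_a$.

The same computation applies on each stratum. The truncated supertrace on $K_i$ tends to $-\frac12$, since the Dirichlet and Robin boundary terms are $-\frac14$ and $\frac14$. With the signs $(-1)^{|I|}$, we obtain the theorem with $\frac12+\eta_{a_i}$ in place of $\varphi$. Finally take $f=1$ and $(X,D,E)=(\bbP^n,\bbP^{n-1},\cO)$. Comparing \eqref{MS} with \eqref{HRR} for every $n$ shows that $\frac12+\eta_a=\varphi$.
\end{proof}

By proposition~\ref{anomaly} and \eqref{varint}, it follows that $\delta$ does not change when $h$ is multiplied by $e^f$. In the spirit of the Wess--Zumino consistency condition, this already controls the dependence on the K\"ahler metric.

\begin{corollary}\label{invariance}
For fixed types, $\delta$ depends on $(g,h)$ only through the K\"ahler class.
\end{corollary}

\begin{proof}
Let $(\omega_0,h_0)$ and $(\omega_1,h_1)$ be two pairs, with $\omega_1=\omega_0+i\pa\db u$ and $u\in\cC$. Choose $\chi:\bbP^1\to[0,1]$ equal to $j$ near a point $p_j$, for $j=0,1$. On $X\times\bbP^1$ the pair
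\[
\Omega=\omega_0+i\pa\db(\chi u)+C\omega_{FS},\qquad H=(1-\chi)h_0+\chi h_1
\]
is admissible K\"ahler for large $C$. Let $\Delta=\delta(E)-\delta(E\boxtimes\cO(-1))$ for this pair. By theorem~\ref{local}, $\Delta$ is independent of the metric on $\cO(-1)$.

Choose that metric so that $\cO(-1)$ is isometrically trivial outside a small disc around $p_j$. Deform $(\Omega,H)$ linearly to the product $(\omega_j+C\omega_{FS},h_j)$. The deformation is supported where the two bundles are isometric. By proposition~\ref{anomaly} and \eqref{varint}, it does not change $\Delta$. By \eqref{kunneth} and \eqref{varint}, we then have $\Delta=\delta(\omega_j,h_j)+\text{const}$, with a constant independent of $j$.
\end{proof}

\section{Reduction to the normal bundle}\label{s6}

Let $D'=D-D_1$. Let $\pi:P\to D_1$ be the projective completion of $N_1$, with zero section $D_1$ and section at infinity $D_\infty$.

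\begin{proposition}\label{neck}
The number $\delta(X,D,E)-\delta(X,D',E)$ is unchanged if $(X,D_1,D',E)$ is replaced by $(P,D_1,\pi^*D',\pi^*E(-D_\infty))$. The K\"ahler class on $P$ is the pulled back class plus any sufficiently small positive multiple of $[D_\infty]$.
\end{proposition}

\begin{proof}
Fix an admissible K\"ahler pair $(\omega',h')$ for $D'$, and put $y=-\log|s_1|^2$. Scale $|s_1|$ so that $\{y>-1\}$ is a tubular neighbourhood of $D_1$. We shall express the difference as a limit that involves only the restrictions of these data to $D_1$. Since the restrictions extend to $P$, this proves the proposition.

\emph{The metrics.} Choose decreasing convex functions $\psi_c,\psi_s$ on $\bbR$ with small derivatives. We require them to be affine on $(-\infty,-2]$, strictly convex on $(-2,\infty)$, and to have the same derivative on $(-\infty,1]$. For large $y$ we take
\[
\psi_c=-a_1(1+b_1/y)\log y,\qquad \psi_s=e^{-y}.
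\]
Add to $\omega'$ the $i\pa\db$ of a function of $y$ with derivative $\kappa(y)\psi_\bullet'(y-L)$, where $\kappa$ rises from $0$ to $1$ on $[0,1]$ and $L$ is large. In case $c$, also multiply $h'$ by a fixed positive function of $y-L$, equal to $1$ for $y\le L+1$ and to $(y-L)^{\alpha_1}$ near infinity. We get admissible K\"ahler pairs for $D$ and $D'$ that agree on $\{y\le L+1\}$. By corollary~\ref{invariance}, we may use them for any $L$.

In the coordinate $e^{L/2}z_1$ these pairs converge on $\{y\ge L-1\}$, in the topology of $\cC$. The limits live on a disc bundle in $N_1$ and depend only on the restricted data.

For the intersection metrics, use in both cases the auxiliary metric $g^0+\psi_s''(y-L)|\pa y|^2$. Take for the auxiliary norm of $s_1$ a fixed function of $y-L$, equal to $1$ for $y\le L+1$. The two currents $\gamma$ then agree on $\{y<L+1\}$, and the difference of their integrals converges to a number determined by the restricted data. The term containing $R(c_1(L_1))$ is an integral over $D_1$. It remains to treat the ratio of the two Quillen metrics.

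\emph{Inserting a neck.} Add $\kappa(y)\kappa(L-y)|\pa y|^2$ to both metrics. Multiply both bundle metrics by a smoothing of $\exp(-\frac12\min(\max(y,0),L))$ that is constant for $y\ge L$. The metrics are no longer K\"ahler, but by proposition~\ref{anomaly} and \eqref{MS} the ratio is unchanged. The region $\{0\le y\le L\}$ is now a cylindrical neck, whose local geometry is bounded uniformly in $L$. There $\varrho\asymp1$ and $w\asymp e^{-y/2}$. The hypotheses of lemma~\ref{dolb} hold uniformly in $L$, so the spectral gap is uniform.

\emph{The determinants.} Replace $r_1$ by a smoothing of $\max(y,0)-L$ on $\{y\le L\}$. On $\{y\ge L\}$ take $\log(1+y-L)$ in case $c$ and $0$ in case $s$. Let $d_p(t)$ be the difference of the terms $\Str_p(\sN e^{-t\Box})$ for the two pairs. It satisfies \eqref{box} uniformly in $L$. If some $p_j$ is comparable to $|p|$, this is proved as before. If $-p_1$ is comparable to $|p|$, we pair the two cases with each other: their operators coincide on $\{r_1<0\}$, and finite propagation speed applies.

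Both complexes have the same cohomology, so $\sum_pd_p(\infty)=0$. The proof of \eqref{large} now gives $\sum_pd_p(t)=O(e^{-\eps t})$, uniformly in $L$. For fixed $t$, each $d_p(t)$ converges as $L\to\infty$. Indeed, the data converge smoothly on compact sets to complete metrics over $N_1$, determined by the restricted data. Hence $\sum_pd_p(t)$ converges.

As $t\to0$, the terms supported in $\{r_1<0\}$ are uniformly $O(t^\infty)$, and by \eqref{box} so is their sum. The sum of the other terms has an expansion that is uniform in $L$, by proposition~\ref{expansion}. Its coefficients converge because the function does. So the difference of the two numbers $\zeta_E'(0)$ converges to a limit of the required kind.

\emph{The $L^2$ metrics.} Represent a basis of $H^\bullet(X,E)$ by fixed smooth forms $f_j$ on $X$. Their norms are uniformly bounded, and their norms on $\{y\ge L/2\}$ tend to $0$. By the uniform gap,
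\[
\langle\Pi f_j,f_{j'}\rangle=\langle e^{-t\Box}f_j,f_{j'}\rangle+O(e^{-\eps t}).
\]
For fixed $t$, finite propagation speed shows that the first term on the right is the same in both cases, up to $o(1)$. So the two Gram matrices differ by $o(1)$. They are uniformly positive by the last assertion of lemma~\ref{dolb}. The ratio of the $L^2$ metrics therefore tends to $1$.
\end{proof}

\section{The defect as a characteristic number}\label{s7}

Let $(B,\omega_B)$ be a compact K\"ahler manifold of dimension $d$. Let $N_1,\dots,N_q$ be Hermitian line bundles on $B$ with curvature forms $\Theta_i$, and let $E$ be a Hermitian vector bundle. The \textbf{model} is the fibre product $P$ of the projective completions of the $N_i$. Its divisors $D_i$ come from the zero sections, and its bundle is the pull-back of $E$ twisted by $\cO(-\sum D_{i,\infty})$. This bundle is acyclic on each fibre.

Let $y_i=-\log|v_i|^2$ for $v_i\in N_i$. Fix strictly convex functions $\psi_i$, equal to $-a_i(1+b_i/y)\log y$ near $+\infty$ and to $-\beta_iy+e^y$ near $-\infty$. Fix also admissible fibre metrics on the twisting bundles, depending only on the $y_i$. Assume that $\sum\beta_i|\Theta_i|<1$ in operator norm. The forms
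\begin{equation}\label{path}
\omega_\sigma=\omega_B+\sum_i\big(\sigma\psi_i'\,\Theta_i+\psi_i''\,i\pa y_i\wedge\db y_i\big),\qquad 0\le\sigma\le1,
\end{equation}
define admissible metrics, and $\omega_1$ is admissible K\"ahler. Write $\delta(\omega_B)$ for its defect.

\begin{lemma}\label{density}
We have $\delta(\omega_B)=\int_B\Psi_d$. Here $\Psi_d$ is a natural form of top degree, given by a smooth function of a finite jet of the metrics on $B$, $N_i$ and $E$. It vanishes wherever $B$ is locally a product with a flat factor $\bbC$ and the Hermitian bundles are pulled back from the other factor.
\end{lemma}

\begin{proof}
For $\sigma=0$, Fourier decomposition along the fibres splits the complex, together with its models at infinity, into the orthogonal sum of the tensor products
\[
L^2\Omega^{0,\bullet}\Big(B,E\otimes\bigotimes N_i^{-k_i}\Big)\,\hat\otimes\,\bigotimes_iC_{i,k_i},\qquad k\in\bbZ^q .
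\]
Here $C_{i,k}$ is the $k$th mode of the Dolbeault complex of the $i$th fibre. It is acyclic, so its relative heat supertrace is zero. The heat traces on $B$ grow polynomially in $k$, and those on the fibres decay rapidly. Thus $\vartheta=0$ if $q\ge2$. If $q=1$, then $\vartheta=\sum_k\chi(B,E\otimes N_1^{-k})\,\vartheta_k$, with $\vartheta_k$ independent of $B$. In both cases, $\zeta_E'(0)$ is a universal combination of Chern numbers of $(B,N_i,E)$.

By proposition~\ref{anomaly}, passing to $\sigma=1$ adds $\int_0^1\LIM\RStr(Qe^{-t\Box})\,d\sigma$. Integrate \eqref{levi} over the fibres of $P\to B$ first. This writes the added term as the integral of a natural form on $B$. The form vanishes in the presence of a flat factor, since $Q$ acts trivially on that factor and its heat kernel has supertrace zero.

The same arguments apply to the smooth K\"ahler metric $g^0$ obtained by taking $\psi_i=e^{-y}$ near $+\infty$. Take the other auxiliary metrics to be the given ones times fixed functions of the $y_i$. Then the fibre integral of $\gamma$ is a natural form on $B$. In the presence of a flat factor it is pulled back from the other factor, so it has no component of top degree.
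\end{proof}

\begin{lemma}\label{chern}
The number $\delta(\omega_B)$ is a universal linear combination of the Chern numbers of $(B,N_1,\dots,N_q,E)$.
\end{lemma}

\begin{proof}
We show that $\delta(\lambda\omega_B)$ converges to such a combination as $\lambda\to\infty$, and that it is an affine function of $\lambda\ge1$. It is then constant.

The first assertion follows from Gilkey's argument \cite{Gi}. In K\"ahler normal coordinates and normal frames, $\Psi_d/dv$ is a unitarily invariant function of the Taylor coefficients of the K\"ahler potential and of the bundle metrics. Each coefficient is symmetric in its holomorphic indices and in its antiholomorphic indices. Under $\omega_B\mapsto\lambda\omega_B$ it scales by $\lambda^{-w/2}$, where $w\ge2$, with equality only for curvature tensors. Expand $\Psi_d/dv$ by Taylor's formula. Each homogeneous term vanishes on data that do not involve the last coordinate. By Weyl's second fundamental theorem, it is a sum of contractions containing an antisymmetrization over $d$ pairs of indices. The $d$ holomorphic indices must belong to distinct factors, and so must the $d$ antiholomorphic ones. So the total weight is at least $2d$, and the terms of weight $2d$ are Chern forms. Since $dv$ scales by $\lambda^d$, the assertion follows.

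For the second assertion we use dimension $d+1$. Let $\mathcal Pf$ be the linearization of $\Psi_{d+1}$ when the metric of $E$ is multiplied by $e^{-f}$. By corollary~\ref{invariance}, $\int\mathcal Pf=0$ on every compact base. Every jet with $\sum\beta_i|\Theta_i|<1$ occurs on a torus satisfying this inequality everywhere, as one sees by cutting off the potentials slowly in $\log|z|$. So the transpose of $\mathcal P$ annihilates the constants identically. Integration by parts then gives $\mathcal Pf=d(\mathcal Jf)$ for a natural differential operator $\mathcal J$.

Write locally $\omega_B=i\pa\db\phi$. On the product of this open set with $\bbC_w$, put $\xi=w+\bar w+\eps\phi$, and consider the K\"ahler form
\[
i\pa\db(\xi^2/2)=\lambda\omega_B+i\pa\xi\wedge\db\xi,\qquad\lambda=\eps\xi>1 .
\]
Pull back the bundles, and multiply the metric of $E$ by $e^{-f(\xi)}$. This adds the curvature $\eps f'\omega_B+f''\,i\pa\xi\wedge\db\xi$. A change of $\phi$ amounts to a holomorphic translation of $w$. So a natural form, contracted with $\pa/\pa\operatorname{Im}w$, defines a global form on $B\times\{\xi>1/\eps\}$. Let $\mathcal L$ be the integral over $B$ of the coefficient of $i\pa\xi\wedge\db\xi$ in $\Psi_{d+1}$. It is a smooth function of
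\[
\eps,\quad\lambda,\quad f_1=\eps f',\quad f_2=f'',\quad f_3=f''',\ \dots
\]
down to $\eps=0$. By Stokes' formula, the first variation of $\int\mathcal L\,d\xi$ at $f=0$ vanishes for compactly supported variations. Since $\pa_\xi=\eps\pa_\lambda$, this says that
\[
-\eps^2\pa_\lambda\pa_{f_1}\mathcal L+\eps^2\pa_\lambda^2\pa_{f_2}\mathcal L+O(\eps^3)=0 .
\]

At $\eps=0$ the metric is the product of $\lambda\omega_B$ with the flat plane. If $f_2=f_3=\dots=0$, there is a flat factor for every $f_1$, so $\pa_{f_1}\mathcal L=0$. If only $f_2$ is nonzero, and it is positive, the data are locally those of the product of $B$ with a flat torus of area $2\pi/f_2$ carrying a line bundle of degree one. Then \eqref{kunneth} and \eqref{varint} give $\pa_\lambda\mathcal L=\frac{f_2}{2\pi}\pa_\lambda\delta(\lambda\omega_B)$. Dividing the displayed equation by $\eps^2$ and letting $\eps\to0$, we obtain $\pa_\lambda^2\delta(\lambda\omega_B)=0$.
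\end{proof}

\begin{proposition}\label{universal}
There are power series $S_{a,b,\alpha}$ such that, for every admissible K\"ahler pair,
\begin{equation}\label{defect}
\delta(X,D,E)=\sum_i\int_{D_i}\Td(D_i)\ch(E)\,S_{a_i,b_i,\alpha_i}(c_1(N_i)).
\end{equation}
\end{proposition}

\begin{proof}
Define $S$ recursively so that \eqref{defect} holds for the models with $q=1$ over $(B,N,E)=(\bbP^d,\cO(1),\cO)$, $d\ge0$. By lemma~\ref{chern} and proposition~\ref{neck}, $S$ depends only on the type.

The rational complex cobordism of tuples $(B,N_1,\dots,N_q,E)$ is spanned by products $B=\bbP^{d_1}\times\dots\times\bbP^{d_q}\times B'$. Here $N_i$ is $\cO(1)$ on the $i$th factor, $B'$ is a product of projective spaces, and $E$ is a sum of line bundles on $B'$. The corresponding model is a product $P_1\times\dots\times P_q\times B'$, defined over $\bbZ$. The K\"unneth isomorphism is an isometry for the Quillen metrics. It is also one for the intersection metrics, by \eqref{intARR}, \eqref{HRR} and the projection formula. Each $P_i$ is acyclic. So the defect is $0$ if $q\ge2$, and is $\delta(P_1)\chi(B',E)$ if $q=1$. This agrees with \eqref{defect}, whose right side vanishes on every model with $q\ge2$. By lemma~\ref{chern}, \eqref{defect} holds for all models.

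In general we use induction on $q$. If \eqref{defect} is known for $q-1$ components, proposition~\ref{neck} shows that the difference of its two sides is unchanged when $X$ is replaced by the completed normal bundle of any $D_i$. Do this for $i=1,\dots,q$ in turn. Either one of the divisors becomes empty, or we arrive at a model over $D_1\cap\dots\cap D_q$.
\end{proof}

\section{The genus of a cusp}\label{s8}

Fix $a$ and $\alpha$, and write $S_b=S_{a,b,\alpha}$. Put
\[
c=\frac{1-\alpha}2,\qquad \mathcal D=c+\frac b2\,\pa_x,\qquad F^\flat(x)=2F(2x)-F(x).
\]

\subsection{A double cover}
Let $B$ be the $d$th power of an elliptic curve with everywhere good reduction over a number field. We use its abelian scheme, and divide arithmetic degrees by the degree of the field. Let $N$ be the product principal polarization, with translation invariant curvature $\Theta$. Put $\omega_B=\lambda\Theta$ and $x=c_1(N)$, so that $\int_BF(x)=F^{(d)}(0)$. For $j\in\{0,1\}$, put
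\[
\langle F\rangle=\int_B\big(F(x)+e^{-2jx}F(-x)\big).
\]
A power series with $\langle F\rangle=0$ for all $d$ and both values of $j$ is zero.

Let $X'$ and $X$ be the projective completions of $N$ and $N^2$, with cusps along both sections. They are related by $v\mapsto v^2$. Let $E=\cO(jD_\infty)$ on $X$, and let $E'$ be its pull-back. On $X'$ put $y=-\log|v|^2$. Take $\omega=\omega_B+i\pa\db\psi(y)$, and let $h(y)$ be the squared norm of the canonical section of $E'$. We require that $\psi''$ be even, that $\psi'(+\infty)=0$, and that $h(-y)=e^{-2jy}h(y)$. Near $y=+\infty$ we prescribe them in terms of a parameter $r=\log y+o(1)$:
\begin{equation}\label{end}
y=e^r-br-\tfrac b2,\qquad\sqrt{\psi''}\,dy=\sqrt a\,dr,\qquad h\sqrt{\psi''}=\sqrt a\,e^{-2cr}.
\end{equation}
Then $\psi'=-a(e^{-r}+\frac b2e^{-2r}+\cdots)$. Both cusps have type $(a,b,\alpha)$. The metrics induced on the normal bundles and on $E'$ along the cusps are the given metrics on the powers of $N$.

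These metrics descend to $X$, where $y$ is doubled and areas are halved. By \eqref{area}, the type there is $(a,2b,\alpha)$, and the normal metrics acquire a factor $2^{2b}$. The metrics on $E$ along the cusps acquire a factor $2^{-\alpha}$.

Write $\ell=-2\adeg(\det H^\bullet,\|\cdot\|_Q)$. The involution $v\mapsto-v$ splits $\ell(X')$ as $\ell^++\ell^-$. Put $\Sigma=\sum_{k=0}^{2j}(-1)^k\ell(B,N^{-k})$. We shall prove below that, as $\lambda\to\infty$,
\begin{equation}\label{equiv}
\begin{gathered}
\ell^+-\ell^-=\Sigma+\langle V\rangle+o(1),\\
V=\mathcal D\big[R^\flat-\eta^\flat\log a+4\eta(2x)\log2\big]+\tfrac12\varphi^\flat\log a+\tfrac12\log2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{cover}
Formula \eqref{equiv} implies that $S_b$ is given by \eqref{genus}.
\end{lemma}

\begin{proof}
The complex on $X$ is the even part of that on $X'$, with two changes. The squared norms are halved, and $r$ is shifted by $\log2$ at each cusp. On the line, the heat density of $a^{-1}(-\pa_r^2+c^2)$ is $\sqrt{a/4\pi t}\,e^{-c^2t/a}$. It contributes $-c$ per unit length to $\zeta'(0)$. Thus
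\[
\ell(X)=\ell^+-\chi(X,E)\log2+\langle c\log2\rangle,\qquad \chi(X,E)=\big\langle\tfrac1{2x}+\varphi(2x)\big\rangle,
\]
and \eqref{equiv} gives
\[
2\ell(X)-\ell(X')=\Sigma+\big\langle V+\big(2c-\tfrac1x-2\varphi(2x)\big)\log2\big\rangle+o(1).
\]

We compute the same number from \eqref{intARR} and \eqref{defect}. Both logarithmic tangent bundles are extensions of $TB$ by $\cO$, so the $R$-terms vanish. The differential of the covering is an isometry between them. It is the identity on $TB$ and multiplication by $2$ on $\cO$. By the projection formula, the terms with $I=\emptyset$ contribute
\[
-\tfrac12\log4\int_{X'}\ch(E')=-\langle1/x\rangle\log2 .
\]
Next, $\varphi^\flat(x)+e^{-2jx}\varphi^\flat(-x)=\sum_{k=0}^{2j}(-1)^ke^{-kx}$. So, without the factors $2^{2b}$ and $2^{-\alpha}$, the boundary terms contribute $\Sigma+o(1)$, by the theorem of Gillet and Soul\'e on $B$. The error arises because the metric on $D_\infty$ is $(\lambda+\psi'(-\infty))\Theta$. Restoring the two factors by \eqref{varint}, we get
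\begin{multline*}
2\ell(X)-\ell(X')=\Sigma+\big\langle\big(4b\varphi'(2x)-2\alpha\varphi(2x)-\tfrac1x\big)\log2\big\rangle\\
+\big\langle2S_{2b}(2x)-S_b(x)\big\rangle+o(1).
\end{multline*}
Comparing the two expressions gives
\[
2S_{2b}(2x)-S_b(x)=V-4\log2\cdot\mathcal D[\eta(2x)].
\]
The series \eqref{genus} satisfies this equation. The difference $A_b$ of two solutions satisfies $A_b(x)=2^{-p}A_{b/2^p}(x/2^p)$ for every $p$. By proposition~\ref{anomaly}, the coefficients of $S_b$ are continuous in $b$. Hence $A_b=0$.
\end{proof}

To prove \eqref{equiv} we use the path \eqref{path}. We first treat its endpoint $\sigma=0$, and then the variation along it.

\subsection{The product metric}
For $\sigma=0$, the complex is the sum over $k\in\bbZ$ of $L^2\Omega^{0,\bullet}(B,N^{-k})\,\hat\otimes\,C_k$. The complex $C_k$ is unitarily equivalent to $\pa_l+\pa_lW$ on $L^2(dl)$, where
\[
dl=\sqrt{\psi''}\,dy,\qquad e^{-2W}=e^{-ky}h\sqrt{\psi''} .
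\]
It has the kernel $e^{-W}$, corresponding to $v^k$, if $0\le k\le2j$. Otherwise it is acyclic. Put $c_k=c-kb/2$.

\begin{lemma}\label{modes}
The logarithm of the squared Quillen norm of the generator of $\det H^\bullet(C_k)$ is $u(k)+u(2j-k)$, where
\begin{gather*}
u(k)=\sgn(k)\Big(c_k\log\frac{|k|}{\sqrt a}+\frac{\log a+kb}4\Big)\quad(k\ne0),\\
u(0)=\frac{\log a}4+\frac{\log2}2 .
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{end}, $e^{-2W}=\sqrt a\,\exp(kb/2-ke^r-2c_kr)$ near $y=+\infty$. There the equation $(\Box_k+z)f=0$ in degree $0$ reads
\[
-f_{rr}+\big(\tfrac14\xi^2-\kappa\xi+\mu^2\big)f=0,
\]
with $\xi=|k|e^r$, $\kappa=\sgn(k)(\frac12-c_k)$ and $\mu^2=c_k^2+az$. Take the decaying solution
\[
f_+=a^{\frac14-\frac\kappa2}\,\xi^{-1/2}\,\mathsf W_{\kappa,\mu}(\xi)\quad(k\ne0),\qquad f_+=2^{-1/2}e^{-\mu r}\quad(k=0),
\]
where $\mathsf W$ is the Whittaker function. Define $f_-$ at the other end in the same way, with $2j-k$ in place of $k$.

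For $k\ne0$ the leading term of $f_+$ at infinity is independent of $z$. For $k=0$, its value at the endpoint $r=0$ of the reference half-line is independent of $z$. By Green's formula, the logarithmic $z$-derivative of the Wronskian $\mathrm{Wr}=f_+\pa_lf_--f_-\pa_lf_+$ is therefore the relative trace of the resolvent. So $\det(\Box_k+z)$ is a constant multiple of $\mathrm{Wr}$, as in the Gelfand--Yaglom formula.

To find the constant, let $z\to\infty$. The logarithm of a zeta determinant has no constant term in its expansion. We have
\[
\mathsf W_{\kappa,\mu}(\xi)\sim\frac{\Gamma(2\mu)}{\Gamma(\frac12+\mu-\kappa)}\,\xi^{\frac12-\mu}.
\]
By Stirling's formula, $\log f_+$ has constant term $-\frac12\log2$ at a fixed point of the end, and this also holds for $k=0$. The same is true of $f_-$. By the WKB approximation, crossing the compact middle part and forming the Wronskian gives a factor asymptotic to $2\sqrt z\,e^{\sqrt z\cdot\text{length}}$. So $\log\mathrm{Wr}$ has no constant term either, and $\det(\Box_k+z)=\mathrm{Wr}$.

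At $z=0$, the asymptotics $\mathsf W_{\kappa,\mu}(\xi)\sim\xi^\kappa e^{-\xi/2}$ show that
\[
f_+=e^{-u(k)}e^{-W}\quad(k\ge0),\qquad f_+=e^{-u(k)}e^{-W}\int_l^\infty e^{2W}dl\quad(k<0).
\]
In the acyclic case, $\mathrm{Wr}(0)=e^{-u(k)-u(2j-k)}$. Otherwise $\mathrm{Wr}(0)=0$, and $\mathrm{Wr}'(0)=\int f_+f_-\,dl=e^{-u(k)-u(2j-k)}\|v^k\|^2$.
\end{proof}

Let $\zeta_k$ be the zeta function of $C_k$. The fibre part of the zeta function for $\ell^+-\ell^-$ is $\sum_k(-1)^k\chi(B,N^{-k})\zeta_k(s)$. Its analytic continuation is given by Abel summation. To see this, insert a rotation in \eqref{levi} and take the $k$th Fourier coefficient, $k\ne0$. For $t\le1/|k|$, the heat trace of $C_k$ is, to any order in $t$, a finite sum of terms
\[
t^{(p-1)/2}\int\widehat F_p(\rho,k\sqrt t/\rho)\,\frac{d\rho}\rho .
\]
For $t\ge1/|k|$, both it and these terms decay rapidly in $k$, since $\Box_k\ge k^2/C$ for large $|k|$. Thus $\zeta_k(s)$ has an expansion in powers $|k|^{1-p-2s}$ as $k\to\pm\infty$, with meromorphic coefficients. The alternating sum of each power is continued by Abel summation.

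Put $R_0(x)=\sum_{p\text{ odd}}2\zeta'(-p)x^p/p!$. Coefficientwise in $x$, the Abel sums are
\begin{gather*}
\sum_{k\ne0}(-1)^k\sgn(k)\,e^{-kx}=2\eta^\flat,\\
\sum_{k\ne0}(-1)^k\sgn(k)\log|k|\,e^{-kx}=R_0^\flat+4\eta(2x)\log2 .
\end{gather*}
Multiplication by $c_k$ corresponds to $\mathcal D$. By lemma~\ref{modes}, for $\sigma=0$ we have $\ell^+-\ell^-=\Sigma+\langle V_0\rangle$, with
\begin{equation}\label{V0}
V_0=\sum_k(-1)^ku(k)e^{-kx}=V-\mathcal D(R-R_0)^\flat-\tfrac b2\,\pa_x\eta^\flat .
\end{equation}

\subsection{From the product metric to the K\"ahler metric}
By the proof of proposition~\ref{anomaly}, $\pa_\sigma(\ell^+-\ell^-)=\LIM\RStr(\iota Qe^{-t\Box})$, where $\iota$ is the involution.

\begin{lemma}\label{twist}
As $\lambda\to\infty$, the integral of this expression over $\sigma\in[0,1]$ tends to $\big\langle\mathcal D(R-R_0)^\flat+\frac b2\pa_x\eta^\flat\big\rangle$.
\end{lemma}

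\begin{proof}
In orthonormal coordinates on $B$, write $\Theta=\sum f_p\,i\,dw_p\wedge d\bar w_p$, with $f_p=1/\lambda$. The expression is $\lambda^d$ times a local density, which is a smooth function of $(f_1,\dots,f_d)$. It vanishes if some $f_p=0$, as in lemma~\ref{density}. So the limit is the Taylor coefficient of $f_1\cdots f_d$.

Let $P_p$ be the projection onto forms that do not contain $d\bar w_p$. The $L^2$ product is that for $\sigma=0$, multiplied by $\prod(1+\sigma f_p\psi')^{P_p}$. Thus on the $k$th mode, $\Box$ is the sum of three parts:
\begin{itemize}
\item the Laplacian of $C_k$ with this additional weight;
\item the terms $(1+\sigma f_p\psi')^{-1}\big(\frac12\nabla_p^*\nabla_p+kf_p(P_p-\frac12)\big)$;
\item terms containing $f_p$ that are odd in the $p$th pair of Clifford variables.
\end{itemize}
The $p$th Clifford variables always come with a factor $f_p$, and both are needed for a nonzero supertrace. In the Duhamel expansion modulo the $f_p^2$, only the combinations $f_pP_p$ can therefore contribute. Put $x=t\sum f_pP_p$. The flat heat kernel on the diagonal is $t^{-d}$, and the coefficient of $f_1\cdots f_d$ in $t^{-d}\operatorname{str}F(x)$ is $F^{(d)}(0)$. The limit is thus obtained by applying $\int_0^1d\sigma\int_B\LIM$ to the formal series
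\begin{equation}\label{reduced}
\sum_k(-1)^ke^{-kx}\RStr\Big(\frac{x\psi'}t\,e^{-t\Box_{k,\sigma}}\Big).
\end{equation}
Here $\Box_{k,\sigma}$ is the Laplacian of $C_k$ with $W$ replaced by $W-\sigma x\psi'/2t$.

Extend $r$ to the whole line by $dl=\sqrt a\,dr$, and put $\hbar=\sqrt{t/a}$. Then
\[
t\Box_{k,\sigma}=-\hbar^2\pa_r^2+\wp^2\mp\hbar\,\pa_r\wp,\qquad \wp=\hbar\,\pa_r(W-\sigma x\psi'/2t).
\]
The semiclassical parametrix gives the supertrace density $\pi^{-1/2}e^{-\wp^2}d\wp$. The corrections are $\hbar^{2p}e^{-\wp^2}dr$, $p\ge1$, times polynomials in $\wp$ and its $r$-derivatives. Only even powers occur, because $\hbar\mapsto-\hbar$ exchanges the two operators. Each Taylor coefficient in $x$ loses only a fixed power of $\hbar$, so the expansion applies coefficientwise.

Poisson summation replaces $\sum_k(-1)^ke^{-kx}$ by $\sum_m\int dk\,e^{-kx_m}$, where $x_m=x-2\pi im$ and $m\in\bbZ+\frac12$. Since $m\ne0$, compact intervals of $r$ contribute $O(t^\infty)$. At the end $y\to+\infty$, put $Y=\hbar e^r$. Then
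\begin{gather*}
\frac{x\psi'}t=-\frac x{\hbar Y}-\frac{bx}{2Y^2}+O(\hbar),\qquad \wp=\wp_0+\hbar\wp_1+O(\hbar^2),\\
\wp_0=\frac{kY}2-\frac{\sigma x}{2Y},\qquad \wp_1=c_k-\frac{\sigma bx}{2Y^2}.
\end{gather*}
With $G=\pi^{-1/2}e^{-\wp_0^2}$, the density is $G\,d\wp_0+\hbar\,d(\wp_1G)+O(\hbar^2)$. Moreover
\begin{equation}\label{gauss}
\int G\,e^{-kx_m}dk=\frac2Y\,e^{-\Lambda/Y^2},\qquad\Lambda=x_m(\sigma x-x_m)=4\pi^2m^2+O(x).
\end{equation}
After summation over $k$, all terms and errors are integrable over $0<Y<\infty$. At $0$ this follows from \eqref{gauss}, and at $\infty$ from the factor $1/Y$ in $x\psi'/t$. Integrating by parts, the coefficient of $\hbar^0$ is the sum and integral of
\[
-\frac x{Y^2}\,\wp_1G\,dY-\frac{bx}{2Y^2}\,G\,d\wp_0=-\frac{xG}{Y^2}\Big(c-\frac b4\Big(k+\frac{\sigma x}{Y^2}\Big)\Big)dY .
\]
In \eqref{gauss}, inserting $k+\sigma x/Y^2$ multiplies the result by $2\Lambda/(x_mY^2)$. The $m$th term is therefore $-\frac x\Lambda\big(c-\frac b{2x_m}\big)$. Integration over $\sigma$ gives
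\begin{equation}\label{sum}
\sum_{m\in\bbZ+\frac12}\Big(c-\frac b{2x_m}\Big)\frac1{x_m}\log\Big(1-\frac x{2\pi im}\Big).
\end{equation}
Now use
\[
\eta=\sum_{m\in\bbZ\setminus0}\frac1{x_m},\qquad R-R_0=\sum_{m\in\bbZ\setminus0}\frac1{x_m}\log\Big(1-\frac x{2\pi im}\Big),
\]
where the first sum is symmetric. The second identity follows from the first, from $\eta=-\sum_{p\text{ odd}}\zeta(-p)x^p/p!$, and from $\frac{\log(1-w)}{1-w}=-\sum_p(1+\dots+\frac1p)w^p$. Series of this kind for $R$ occur in \cite{BG}. The operation $\flat$ replaces $\bbZ\setminus0$ by $\bbZ+\frac12$ in both sums. So \eqref{sum} equals $\mathcal D(R-R_0)^\flat+\frac b2\pa_x\eta^\flat$.

At the other end, $\psi'(y)=\psi'(-\infty)-\psi'(-y)$. The constant contributes to \eqref{reduced} a multiple of $t^{-1}$ times the equivariant heat supertrace cut off to that end. By the trace property, the $t$-derivative of this supertrace is supported where the cutoff varies, so it is $O(t^\infty)$. The constant thus contributes nothing to $\LIM$. The rest is the same computation with $(x,k)$ replaced by $(-x,2j-k)$, and gives the second half of $\langle\cdot\rangle$.
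\end{proof}

Lemma~\ref{twist} and \eqref{V0} prove \eqref{equiv}. Combining lemma~\ref{cover}, proposition~\ref{universal} and \eqref{intARR}, we obtain our main result.

\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold, $D$ a simple normal crossing divisor and $E$ a holomorphic vector bundle on $X$. For every admissible K\"ahler pair of types $(a_i,b_i,\alpha_i)$,
\[
\log\frac{\|\cdot\|_Q^2}{\|\cdot\|_{\mathrm{int}}^2}=\sum_i\int_{D_i}\Td(D_i)\ch(E)\,S_i(c_1(N_i)),
\]
with $S_i$ given by \eqref{genus}. In the arithmetic situation, the Riemann--Roch formula \eqref{ARR} holds.
\end{theorem}

In particular, for fixed types the Quillen metric obeys the anomaly formula \eqref{varint}, even when the K\"ahler class changes.

\begin{remark}
For a hyperbolic curve and $E=\cO$, the type is $(2,0,0)$ and $S(0)=\frac34\log2$. This can be checked with the Selberg trace formula. Each cusp multiplies our determinant by $\sqrt2$ from the parabolic term, by $(2\sqrt{2\pi})^{-1}$ from the reference half-line, and by $2^{-1/12}$ from $\Box=\frac12\Delta$. The product is $e^{-S(0)}\,2^{-1/3}\pi^{-1/2}$. The number $2^{-1/3}\pi^{-1/2}$ is exactly the factor per cusp in the constant $E(g,n)$ of \cite[\S2]{Fr}, which was found there by degenerating compact curves.
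\end{remark}

\section{The curvature of the Quillen metric}\label{s9}

Let $\mathcal X\to B$ be a proper, locally K\"ahler holomorphic submersion. Let $D$ be a simple normal crossing divisor whose strata are smooth over $B$, and let $E$ be a holomorphic vector bundle on $\mathcal X$. Consider admissible K\"ahler pairs of constant types on the fibres. They induce metrics on $E$, on the $N_i$ and on the relative bundles $T_I$ over the open strata.

We call the family \textbf{tame} if the matrices of these metrics, normalized as in \S\ref{s1}, are smooth and satisfy the following locally over $B$. They are uniformly positive, and all their derivatives along the cusp frame and the coordinates of $B$ are bounded. Families of the form \eqref{pot} with smooth data are tame.

\begin{theorem}\label{curv}
For a tame family, the Quillen metric is a smooth metric on the determinant bundle $\lambda(E)\to B$, whether or not the cohomology jumps. Its Chern form is given by \eqref{int.4}.
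\end{theorem}

\begin{proof}
Locally over $B$, choose smooth auxiliary metrics with $g^0$ K\"ahler. By tameness, the construction of $\gamma$ and equation \eqref{gamma} hold on the total space, and the fibre integral of $\gamma$ is smooth. By the curvature theorem of \cite{BGS} and \eqref{gamma}, the intersection metric is smooth, with Chern form the right side of \eqref{int.4}. By theorem~\ref{main}, the Quillen metric differs from it by a locally constant factor.
\end{proof}

Suppose now that $D$ is smooth and that $K_X+D$ is ample on the fibres. Each open fibre has a complete K\"ahler--Einstein metric with $\operatorname{Ric}\omega=-\omega$ \cite{Ko,TY}. The fibres of $D$ have K\"ahler--Einstein forms $\omega_D$.

\begin{corollary}\label{KE}
Let $E=(K_X+D)^\ell$ with $\ell\le0$. The K\"ahler--Einstein metrics form a tame family of admissible K\"ahler pairs. On a connected component $D_i$ of the divisor the type is
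\[
a_i=2,\qquad b_i=\frac{2(n-1)}3\,\frac{c_1(N_i)\cdot K_{D_i}^{n-2}}{K_{D_i}^{n-1}},\qquad\alpha_i=2\ell,
\]
with $b_i=0$ if $n=1$, and the normal metric is Hermite--Einstein. Hence theorem~\ref{main} applies, and
\begin{multline*}
c_1\big(\lambda(E),\|\cdot\|_Q\big)=\Big[\int_{M/B}\Td(T_\emptyset)\,e^{-\ell c_1(T_\emptyset)}\Big]_{[2]}\\
+\Big[\int_{D/B}\Td(T_{D/B})\,\varphi(c_1(N))\Big]_{[2]} .
\end{multline*}
\end{corollary}

\begin{proof}
By \cite[Theorems~2 and~3]{RZ}, the metric has the form $\omega_0+i\pa\db(u-2\log y)$ with $u\in\cC$, and it induces $\omega_D$ on $D$. Moreover $u=u_0+\rho(\beta\log y+u_1)+O(\rho^{1+\eps})$. Let $\Theta$ be the curvature form of $|s|$. The terms of orders $\rho\log\rho$ and $\rho$ in the Monge--Amp\`ere equation give
\[
\operatorname{tr}_{\omega_D}i\pa\db\beta=0,\qquad\operatorname{tr}_{\omega_D}\big(\Theta-\tfrac12i\pa\db u_1\big)=-\tfrac34\beta .
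\]
So $\beta=-2b_i$ is constant on $D_i$. The form $\Theta-\frac12i\pa\db u_1$ is the curvature of the normal metric. It therefore has constant trace $\frac32b_i$, and integration gives the value of $b_i$.

It remains to prove tameness. Trivialize the family locally by vector fields tangent to $D$. The implicit function theorem in the Cheng--Yau H\"older spaces, on which $\Delta-1$ is invertible \cite{Ko}, shows that $u$ depends smoothly on the parameter. Here $\Delta=\operatorname{tr}_\omega i\pa\db$. The form $\omega_D$ is also smooth in the parameter. We must show that the normal metric is smooth.

Near $D$, write $\omega=\omega_{\mathrm{ref}}+i\pa\db v$. Here $\omega_{\mathrm{ref}}$ is built from a smooth extension of $\omega_D$, the constants $b_i$, and a smooth family of Hermite--Einstein metrics on $N$. Then
\[
\log(\omega^n/\omega_{\mathrm{ref}}^n)-v=O(\rho^{3/2}),
\]
and $v$ tends to $0$ at $D$ with its cusp derivatives. Both statements are locally uniform in the parameter. The maximum principle with the barrier $\rho^{3/4}$, together with the Schauder estimates, gives $v=O(\rho^{3/4})$ with derivatives. Hence $(\Delta-1)v=O(\rho^{3/2})$.

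The mean $\bar v(r)$ over the level sets of $r$ near $D_i$ thus satisfies $\bar v''-\bar v'-2\bar v=O(e^{-3r/2})$. It follows that $e^r\bar v=\kappa+O(e^{-r/2})$, locally uniformly in the parameter. All parameter derivatives of $e^r\bar v$ are $O(e^r)$. By interpolation the convergence holds in every $C^p$ norm, so $\kappa$ is smooth. The normal metric is the chosen Hermite--Einstein metric times a constant multiple of $e^{\kappa/2}$, so it is smooth too.

Finally, the residue identifies $E|_D$ with $K_{D/B}^\ell$, isometrically up to a constant. Theorem~\ref{curv} therefore gives the stated formula, where on $D$ the symbol $\Td(T_{D/B})$ is understood to include the twist $\ch(E|_D)=e^{-\ell c_1(T_{D/B})}$. Written out, the boundary term is
\begin{equation}\label{TZform}
\Big[\int_{D/B}\Td(T_{D/B})\,e^{-\ell c_1(T_{D/B})}\,\varphi(c_1(N))\Big]_{[2]} .\qedhere
\end{equation}
\end{proof}

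The Hodge star identifies these Laplacians with those of the Serre dual bundles $K_X\otimes(K_X+D)^{-\ell}$, so the positive weights are covered by duality. For $n=1$, the form \eqref{TZform} is $\frac1{12}\sum c_1(N_i)$. This is the term $-\sum e_i/12$ of \cite{AR}, which equals $-\frac19\omega_{\mathrm{TZ}}$ by \cite{Wolpert}. Thus \eqref{TZform} plays the role of the Takhtajan--Zograf form on the moduli of pairs $(X,D)$ in any dimension.

\begin{thebibliography}{99}
\bibitem{AR} P.~Albin and F.~Rochon, \emph{A local families index formula for $\db$-operators on punctured Riemann surfaces}, arXiv:0801.2127.
\bibitem{AR2} P.~Albin and F.~Rochon, \emph{Families index for manifolds with hyperbolic cusp singularities}, arXiv:0801.1969.
\bibitem{BGV} N.~Berline, E.~Getzler and M.~Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.
\bibitem{BF} R.~Berman and G.~Freixas i Montplet, \emph{An arithmetic Hilbert--Samuel theorem for singular hermitian line bundles and cusp forms}, arXiv:1209.0996.
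\bibitem{BGS} J.-M.~Bismut, H.~Gillet and C.~Soul\'e, \emph{Analytic torsion and holomorphic determinant bundles I--III}, Comm. Math. Phys. 115 (1988).
\bibitem{BG} J.-M.~Bismut and S.~Goette, \emph{Holomorphic equivariant analytic torsions}, Geom. Funct. Anal. 10 (2000).
\bibitem{BKK} J.~I.~Burgos Gil, J.~Kramer and U.~K\"uhn, \emph{Arithmetic characteristic classes of automorphic vector bundles}, arXiv:math/0502085.
\bibitem{CG} J.~Carlson and P.~Griffiths, \emph{A defect relation for equidimensional holomorphic mappings between algebraic varieties}, Ann. of Math. 95 (1972).
\bibitem{CMR} R.~Conlon, R.~Mazzeo and F.~Rochon, \emph{The moduli space of asymptotically cylindrical Calabi--Yau manifolds}, arXiv:1408.6562.
\bibitem{Fi1} S.~Finski, \emph{Analytic torsion for surfaces with cusps I}, arXiv:1812.10442.
\bibitem{Fi2} S.~Finski, \emph{Analytic torsion for surfaces with cusps II}, arXiv:1812.11739.
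\bibitem{Fr} G.~Freixas i Montplet, \emph{An arithmetic Riemann--Roch theorem for pointed stable curves}, arXiv:0710.3374.
\bibitem{FP} G.~Freixas i Montplet and A.~von Pippich, \emph{Riemann--Roch isometries in the non-compact orbifold setting}, arXiv:1604.00284.
\bibitem{Fu} A.~Fujiki, \emph{An $L^2$ Dolbeault lemma and its applications}, Publ. RIMS 28 (1992), 845--884.
\bibitem{Gi} P.~Gilkey, \emph{Curvature and the eigenvalues of the Dolbeault complex for Kaehler manifolds}, Adv. Math. 11 (1973).
\bibitem{GS} H.~Gillet and C.~Soul\'e, \emph{An arithmetic Riemann--Roch theorem}, Invent. Math. 110 (1992).
\bibitem{Ko} R.~Kobayashi, \emph{K\"ahler--Einstein metric on an open algebraic manifold}, Osaka J. Math. 21 (1984).
\bibitem{Muck} B.~Muckenhoupt, \emph{Hardy's inequality with weights}, Studia Math. 44 (1972).
\bibitem{Mu} W.~M\"uller, \emph{Relative zeta functions, relative determinants and scattering theory}, Comm. Math. Phys. 192 (1998).
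\bibitem{RZ} F.~Rochon and Z.~Zhang, \emph{Asymptotics of complete K\"ahler metrics of finite volume on quasiprojective manifolds}, arXiv:1106.0873.
\bibitem{TZ} L.~Takhtajan and P.~Zograf, \emph{A local index theorem for families of $\db$-operators on punctured Riemann surfaces and a new K\"ahler metric on their moduli spaces}, Comm. Math. Phys. 137 (1991).
\bibitem{TY} G.~Tian and S.-T.~Yau, \emph{Existence of K\"ahler--Einstein metrics on complete K\"ahler manifolds and their applications to algebraic geometry}, in Mathematical aspects of string theory, World Scientific, 1987.
\bibitem{Weng} L.~Weng, \emph{$\Omega$-admissible theory II}, Math. Ann. 320 (2001).
\bibitem{Wolpert} S.~Wolpert, \emph{Cusps and the family hyperbolic metric}, Duke Math. J. 138 (2007).
\end{thebibliography}

\end{document}
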